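\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{defi}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Instability of black rings]{Linear and nonlinear instability of thin black rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sufficiently thin Emparan--Reall black ring is an unstable solution of the five-dimensional Einstein vacuum equations. The linearized equations have exponentially growing modes which are smooth across the future horizon, decay at spatial infinity and are not pure gauge. Their number is at least proportional to the ratio of the two radii of the ring. We also construct vacuum spacetimes which converge to the ring in the infinite past and which reach, in every gauge, a fixed distance from the whole black ring family.
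\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In four dimensions, the subextremal Kerr black holes are nonlinearly stable \cite{Hintz,Szeftel}. In higher dimensions, many asymptotically flat vacuum black holes are expected to be unstable. A central example is the black ring of Emparan and Reall \cite{ER1}, a stationary solution of $\Ric(g)=0$ in dimension five whose horizon has topology $S^1\times S^2$. A thin ring looks locally like a boosted black string, that is, like the product of the Schwarzschild metric with a line, seen in a moving frame. Gregory and Laflamme \cite{GL} found that black strings are destabilized by long waves along the line. It has therefore been conjectured since \cite{ER1} that thin rings are unstable.

The evidence for this conjecture is strong. Hovdebo and Myers \cite{HM} computed the growing modes of the boosted string numerically, and formal approximations for thin rings are developed in \cite{EEV,AP}. Santos and Way \cite{SW} found growing modes of the ring itself by numerical methods, and the nonlinear evolution was simulated in \cite{FKT}. For fat rings, a different, axisymmetric instability was detected numerically in \cite{FMR}.

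Much less has been proved. For the static string, Collingbourne \cite{Col} constructed growing modes, and linear instability also follows from the canonical energy method \cite{HW,PW}. For a rotating black hole that method requires axisymmetric perturbations, whereas the Gregory--Laflamme modes of a ring break the symmetry along its circle. On the ring itself, Benomio \cite{Ben} constructed quasimodes for the scalar wave equation and showed that uniform decay cannot be faster than logarithmic. This gives no growing solution, and instability is still treated as conjectural in recent work, see \cite[Section~1.4]{Mar}.

In this paper we prove the conjecture for all sufficiently thin rings, for both the linearized and the full Einstein equations. We know of no earlier proof of a growing gravitational mode, or of nonlinear instability, in the exterior of an asymptotically flat stationary vacuum black hole with nondegenerate horizon.

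The strategy comes from the theory of transverse instability of solitary waves of Rousset and Tzvetkov \cite{RT}. There, following \cite{GHS}, an unstable mode is obtained by bifurcation from a neutral mode, with the transverse frequency as a parameter. One then selects a most unstable mode, so that its harmonics lie in the resolvent set, and uses Grenier's high order approximate solutions \cite{Gre} to conclude with a crude energy estimate. Here the Schwarzschild black hole plays the role of the solitary wave, and the direction along the ring is the transverse one.

Three new difficulties appear. First, as observed in \cite{HM}, a perturbation which is periodic along the ring has a \emph{complex} wave number in the rest frame of the string. The spectral problem is then not self-adjoint, and the modes of \cite{Col} cannot be used. Second, the ring is not a product, and it converges to the string only locally. Approximate eigenfunctions of a non-self-adjoint operator need not be close to true ones, so we need resolvent bounds which are uniform in this singular limit. Third, we must satisfy the constraints and show that the growth is not a coordinate effect.

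Two further ingredients are borrowed. The estimate at the horizon is an elementary version of those of Vasy \cite{Vasy} and Warnick \cite{War}, and expresses the red-shift effect \cite{DR}. The passage from approximate solutions to an exact solution on an infinite time interval is as in Duyckaerts and Merle \cite{DM}; see \cite{DHR} for a related construction for the Einstein equations.

Section~\ref{s2} contains the setting and the statements. Section~\ref{s3} deals with the boosted string and Section~\ref{s4} with the uniform resolvent bounds. The two theorems are proved in Sections~\ref{s5} and~\ref{s6}.

\section{General framework and results}\label{s2}

\subsection{The black ring}
Let $R>1$, $\nu=1/R$ and $\lambda=2\nu/(1+\nu^2)$. Write the points of $\R^4$ as $X=(r_1e^{i\phi},r_2e^{i\psi})$. Let $d=(r_1^2+(r_2-R)^2)^{1/2}$ be the distance to the circle $\{r_1=0,\ r_2=R\}$, and $d_+=(r_1^2+(r_2+R)^2)^{1/2}$. Set
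\begin{gather*}
x=\frac{R^2-|X|^2}{d\,d_+},\qquad y=-\frac{R^2+|X|^2}{d\,d_+},\qquad r=-\frac Ry,\\
\varpi=\frac{R}{x-y}=\frac{d\,d_+}{2R}=\frac r{1+\nu rx}.
\end{gather*}
With $F(\xi)=1+\lambda\xi$ and $G(\xi)=(1-\xi^2)(1+\nu\xi)$, the black ring is the Ricci-flat metric
\begin{multline}\label{ring}
g_R=-\frac{F(y)}{F(x)}\Big(dt-c_\nu\frac{1+y}{F(y)}d\psi\Big)^2\\
+\varpi^2F(x)\Big(-\frac{G(y)\,d\psi^2}{(1+\nu^2)F(y)}-\frac{dy^2}{G(y)}+\gamma_\nu\Big),
\end{multline}
where
$$
\gamma_\nu=\frac{dx^2}{G(x)}+\frac{G(x)\,d\phi^2}{(1+\nu^2)F(x)},\qquad
c_\nu=\Big(\frac{2(1+\nu)^3}{(1-\nu)(1+\nu^2)^3}\Big)^{1/2}.
$$
This is \cite[(14)--(16), (23), (24)]{ER2}, with the angles rescaled to have period $2\pi$. Up to a change of scale, every Emparan--Reall ring is one of the $g_R$. Our normalization puts the horizon at $r=1$, and thin rings correspond to large $R$.

\subsection{The limit model}
Near the ring we use the coordinates $(t,z,Y)$, where $z=R\psi$, $Y=r\mathbf n\in\R^3$ and $\mathbf n=(x,\sqrt{1-x^2}e^{i\phi})\in S^2$. Put
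$$
f=1-\frac1r,\qquad B=(1-\nu^2r^2)f,\qquad A=\frac{c_\nu(1-\nu r)}{rF(y)},
$$
and note that $F(y)=1-2/((1+\nu^2)r)$. For $1<r<R$,
\begin{equation}\label{near}
g_R=-\frac{F(y)}{F(x)}(dt+A\,dz)^2+\frac{\varpi^2F(x)}{r^2}\Big(\frac{B\,dz^2}{(1+\nu^2)F(y)}+\frac{dr^2}B+r^2\gamma_\nu\Big).
\end{equation}
This formula makes sense for $\nu=0$, and then defines $g_\infty$.

We now pass to coordinates which cross the future horizon. Near $r=1$, let $A_1=(-(1+\nu^2)F(y))^{1/2}$. Let $\alpha_\nu$ and $\beta_\nu$ be the residues at $r=1$ of $-AA_1/B$ and $A_1/B$. They are smooth in $\nu$, with $\alpha_0=\sqrt2$ and $\beta_0=1$. Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$. Define $\ell(r)$ for $r>1$ by $\ell'=\chi/(r-1)$, $\ell(3)=0$. \emph{From now on $t$ and $z$ stand for $t+\alpha_\nu\ell$ and $z+\beta_\nu\ell$}, and $\psi=z/R$. We work on $\R\times\Sigma_R$, where
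$$
\Sigma_R=\{X\in\R^4:\ r\ge3/4\},\qquad \Sigma_\infty=\{(z,Y)\in\R^4:\ r\ge 3/4\}.
$$
Cartesian coordinates are $(t,X)$ if $R<\infty$ and $(t,z,Y)$ if $R=\infty$. In the second case we set $d=\varpi=r$ and $X=(z,Y)$.

The metric $g_\infty$ is the boosted black string. Indeed, if
$$
t'=\sqrt2\,t-z,\quad z'=\sqrt2\,z-t,\quad r_*=r+\log(r-1),\quad v=t'+r_*-\ell,
$$
then $r_*-\ell$ extends smoothly across $r=1$ and
\begin{equation}\label{string}
g_\infty=-f\,dv^2+2\,dv\,dr+r^2|d\mathbf n|^2+dz'^2 .
\end{equation}
The field $Z=\partial_{z'}=\partial_t+\sqrt2\partial_z$ is parallel. The Killing field $T=\partial_v=\sqrt2\partial_t+\partial_z$ is timelike for $r>1$ and null for $r=1$.

\begin{lem}\label{geom}
There exists $R_0>10$ such that the following holds uniformly for $R\in[R_0,\infty]$.
\begin{enumerate}
\item[(a)] For $3/4\le r<R$, the components of $g_R$ in the coordinates $(t,z,Y)$ are smooth functions of $(\nu,Y)$, down to $\nu=0$.
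\item[(b)] Let $g_R^0=-dt^2+\frac{1-\lambda}{1-\nu}|dX|^2$. In Cartesian coordinates,
$$|\partial^\alpha(g_R-g^0_R)|\le C_\alpha d^{-1-|\alpha|},\qquad |\partial^\alpha\varpi|\le C_\alpha\varpi\, d^{-|\alpha|}.$$
\item[(c)] The Cartesian components of $g_R$ and $g_R^{-1}$ are bounded with all their derivatives, and $g_R^{tt}\le-1/2$. On $r=3/4$ we have $g_R^{rr}\le-1/4$ and $g_R^{tr}\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The identity
\begin{equation}\label{Fid}
(1+\nu^2)F(\xi)=(1+\nu\xi)^2+\nu^2(1-\xi^2)
\end{equation}
shows that $\gamma_\nu$ is a smooth family of metrics on $S^2$. In \eqref{near}, the coefficient of $dz^2$ is $1/F(y)$ times a smooth function which vanishes at $r=2/(1+\nu^2)$, so it is smooth. Near $r=1$, set $d\tilde t=dt-AA_1\,dr/B$ and $d\tilde z=dz+A_1\,dr/B$ in the original coordinates. Then $dt+A\,dz=d\tilde t+A\,d\tilde z$, and the first two terms in the last bracket of \eqref{near} become $-BA_1^{-2}d\tilde z^2+2A_1^{-1}d\tilde z\,dr$. Our new coordinates differ from $(\tilde t,\tilde z)$ by smooth functions of $(\nu,r)$.

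(b) For $r\le3$ this follows from (a). For $r\ge3$, write $|dX|^2=e_x+e_y$ with $e_x=\varpi^2|d\mathbf n|^2$, and put
$$
\omega_1=\frac{2r_1^2\,d\phi}{d\,d_+},\qquad \omega_2=\frac{2r_2^2\,d\psi}{d\,d_+},\qquad \tau=\frac{x-y}{1-y}.
$$
Using \eqref{Fid}, we rewrite \eqref{ring} as
\begin{multline*}
g_R=-\frac{F(y)}{F(x)}dt^2-\frac{2c_\nu\tau}{F(x)}\,dt\,\omega_2+F(x)\Big(\frac{e_x}{1+\nu x}+\frac{e_y}{1+\nu y}\Big)\\
-\frac{\omega_1^2}{(1+\nu^2)(1+\nu x)}+\Big(\frac{F(x)}{(1+\nu^2)f}-\frac{c_\nu^2\tau^2}{F(x)}\Big)\frac{\omega_2^2}{F(y)}.
\end{multline*}
All denominators are bounded below. The derivatives of order $j$ of $x$, $\tau$, $e_x$, $e_y$ are $O(d^{-j})$. Those of $\omega_1$, $\omega_2$, $\nu(1+x)$, $\nu(1+y)$ are $O(d^{-1-j})$, and those of $\varpi$ are $O(\varpi d^{-j})$. Indeed, the scaling $X\mapsto X/R$ reduces these bounds to the case $R=1$, where they are read off the explicit formulas near the circle and near infinity.

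(c) For $R=\infty$ we have $t=\sqrt2t'+z'$, hence $g_\infty^{tt}=1-2(1-\chi^2/r^2)/f\le-1$. On $r=3/4$, $g_\infty^{rr}=-1/3$ and $g_\infty^{tr}=4\sqrt2/3$. For large $R$, use (a) where $d$ is bounded and (b) where $d$ is large.
\end{proof}

\subsection{The linearized equations}\label{s23}
For a spacetime tensor field $u$ along $\Sigma_R$, $R<\infty$, we set, using Cartesian components,
$$
\|u\|_s=R^{-1/2}\|\varpi^3u\|_{H^s(\Sigma_R)},\qquad s\in\mathbb N .
$$
We say that $u$ has \emph{frequency} $k\in\R$ if $\cL_{\partial_z}u=iku$. When $R<\infty$ it is always understood that $m=Rk$ is an integer. When $R=\infty$ we only consider fields with a frequency, and $\|u\|_s$ is the $H^s$ norm of $r^3u$ on $\Sigma_\infty\cap\{0<z<2\pi\}$. Let $H^s_k$ be the space of fields of frequency $k$ with $\|u\|_s<\infty$, and $H^\infty_k=\bigcap_sH^s_k$.

In the coordinates $(t,z,Y)$, such a field has components $e^{ikz}U(Y)$. We call $U$ its \emph{profile}. On a region $\{r\le\rho\}$, and for $R$ large in terms of $\rho$, the norm $\|u\|_s$ is equivalent to $\|r^3U\|_{H^s}$. The constants depend only on $s$ and on a bound for $|k|$.

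We use two wave operators associated with $g_R$. The first is $\cP^{(1)}_R=\Box=\nabla^\alpha\nabla_\alpha$ on one-forms. The second acts on symmetric two-tensors:
$$
(\cP_R^{(2)}h)_{\alpha\beta}=\Box h_{\alpha\beta}+2\,\mathrm{Riem}_{\alpha\gamma\beta\delta}h^{\gamma\delta}.
$$
Let $\mathcal Bh=\dv h-\frac12d\tr h$, and let $\delta^*$ be the symmetrized covariant derivative. Since $g_R$ is Ricci-flat, we have the classical identities
\begin{equation}\label{lin}
D\Ric(h)=-\tfrac12\cP_R^{(2)}h+\delta^*\mathcal Bh,\qquad \mathcal B\,\cP_R^{(2)}=\cP_R^{(1)}\mathcal B .
\end{equation}
We write $\cP_R$ for either operator, and $P_R(\sigma)u=e^{-\sigma t}\cP_R(e^{\sigma t}u)$ for $u$ independent of $t$.

\begin{defi}
A number $\sigma$ is an \emph{eigenvalue} of $(\cP_R,k)$ if $\Re\sigma>0$ and $P_R(\sigma)$ has a nontrivial kernel in $H^\infty_k$. An \emph{unstable mode} of $g_R$ is a tensor $h=e^{\sigma t}u$, with $\Re\sigma>0$ and $u\in H_k^\infty$, such that $D\Ric(h)=0$, $\mathcal Bh=0$, and $h$ is not of the form $\cL_\xi g_R$ on $\{r>1\}$ for any smooth complex vector field $\xi$.
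\end{defi}

By \eqref{near}, the operator $\varpi^2F(x)P_R(\sigma)$ acts on profiles as
\begin{equation}\label{normal}
a_\nu\partial_r^2+\Delta_{\gamma_\nu}+(b_0+b_1)\partial_r+\Theta,\qquad a_\nu=r(r-1)(1-\nu^2r^2).
\end{equation}
Here $b_0$ is a matrix independent of $(\sigma,k)$, the operator $\Theta$ has order one and only differentiates along the spheres, and $b_1=2\varpi^2F(x)(\sigma g_R^{tr}+ikg_R^{zr})$ is a scalar. Increasing $R_0$ if necessary, we have
\begin{equation}\label{signs}
a_\nu'\ge1/4,\qquad \Re b_1\ge0\qquad\text{for } 3/4\le r\le2,\ \Re\sigma>0 .
\end{equation}

By Lemma~\ref{geom}(c), the slices $\{t=\mathrm{const}\}$ are uniformly spacelike. The boundary $r=3/4$ is spacelike as well, and future causal vectors point out of the domain there. The same is true for metrics $g$ which are $C^0$-close to $g_R$. Hence the standard local theory for linear and quasilinear systems with principal part $g^{\alpha\beta}\partial_\alpha\partial_\beta$ (existence, uniqueness and persistence of regularity, see \cite{HKM}) applies forward in time with no boundary condition. One extends the coefficients and the data across the boundary and uses finite speed of propagation.

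The usual estimates for the energies
$$
E_s(u)=\|u\|_s+\|\partial_tu\|_{s-1}
$$
hold uniformly in $R$. Indeed, the flux through $r=3/4$ has the good sign, and the derivatives of $\log\varpi$ are bounded. For $R=\infty$, the fluxes through $z=0$ and $z=2\pi$ cancel. In particular, solutions of $\cP_Ru=0$ satisfy
\begin{equation}\label{energy}
E_s(u(t))\le C_se^{\Gamma_st}E_s(u(0)),\qquad t\ge0,\ s\ge1,
\end{equation}
with constants independent of $R$ and $k$. Thus every eigenvalue has $\Re\sigma\le\Gamma_1$.

\subsection{Statement of the results}

\begin{theo}[Linear instability]\label{th1}
There exist $R_1$, $\gamma_0>0$ and an interval $I\subset(0,\infty)$ of positive length with the following property. For every $R\in[R_1,\infty)$ and every integer $m$ with $m/R\in I$, the black ring $g_R$ has an unstable mode $e^{\sigma t}u$ with $\cL_{\partial_\psi}u=imu$ and $\Re\sigma\ge\gamma_0$.
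\end{theo}

Nonlinear instability will be observed in the fixed compact region
$$
\cU=\{-1\le t\le0,\ |z|\le1,\ 4\le r\le5\}.
$$
Norms on $\cU$ refer to the coordinates $(t,z,Y)$. We call a smooth Lorentzian metric on $\cU$ \emph{locally stationary} if it has an abelian Lie algebra of Killing fields which contains, for each point of $\cU$, a field that is timelike at this point.

\begin{theo}[Nonlinear instability]\label{th2}
There exist $R_1$, $\gamma_0>0$ and $\eta>0$ such that for every $R\in[R_1,\infty)$ there are an unstable mode $h=e^{\sigma t}u$ of $g_R$, with $\Re\sigma\ge\gamma_0$, and a smooth Lorentzian metric $g$ on $(-\infty,0]\times\Sigma_R$ with $\Ric(g)=0$, which satisfy:
\begin{enumerate}
\item[(i)] for all $s,j$ there is $C$ such that
$$\|\partial_t^j(g-g_R-\Re h)(t)\|_s\le Ce^{2t\Re\sigma},\qquad t\le0;$$
\item[(ii)] $\|g-\tilde g\|_{C^2(\cU)}\ge\eta$ for every locally stationary metric $\tilde g$ on $\cU$.
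\end{enumerate}
In particular, for every $s\ge1$ and every small $\delta>0$ there is a time $T^\delta=|\log\delta|/\Re\sigma+O(1)$ such that $E_s(g-g_R)\le\delta$ at $t=-T^\delta$. The Cauchy development of the vacuum data induced at this time contains $(\cU,g)$.
\end{theo}

At each exterior point of a black ring, some combination of $\partial_t$ and $\partial_\psi$ is timelike. So in (ii) we may take for $\tilde g$ the pull-back of any black ring, of any size, by any embedding of $\cU$ in its exterior. Myers--Perry black holes are also allowed. Theorem~\ref{th2} therefore rules out orbital stability modulo diffeomorphisms and changes of parameters. Since $\varpi\sim|X|^2/(2R)$ at infinity, $g-g_R$ and its derivatives are $O(|X|^{-6})$. The perturbed data are thus asymptotically flat, with the same mass and angular momenta as $g_R$.

The proofs have four steps.
\begin{enumerate}
\item[1.] We continue the dispersion relation of the string analytically near its neutral mode. This gives an eigenvalue whose frequency is real in the frame of the ring.
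\item[2.] We prove an estimate for $P_R(\sigma)$ whose error term is supported at a bounded distance from the horizon, uniformly in $R$. With the maximum principle in $\sigma$, it transfers the eigenvalues of the string to the ring.
\item[3.] Starting from an eigenvalue of the string with almost maximal real part, we solve the reduced Einstein equations on the ring, first to all orders and then exactly. The gauge condition holds because $\cP^{(1)}_\infty$ has no eigenvalue.
\item[4.] We use the parallel field $Z$ to show that the perturbation is incompatible with local stationarity.
\end{enumerate}

\section{Unstable modes of the boosted string}\label{s3}

This section is devoted to the following two statements.

\begin{proposition}\label{exist}
There exists $k\in\R$ such that $(\cP^{(2)}_\infty,k)$ has an eigenvalue.
\end{proposition}

\begin{proposition}\label{gauge}
Let $k\in\R$.
\begin{enumerate}
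\item[(a)] $(\cP_\infty^{(1)},k)$ has no eigenvalue.
\item[(b)] Let $h=e^{\sigma t}u$ solve $\cP_\infty^{(2)}h=0$, with $\Re\sigma>0$ and $0\ne u\in H^\infty_k$. Then $h(Z,\cdot)=0$, and $h$ does not vanish identically on $\cU$.
\end{enumerate}
\end{proposition}

\subsection{Reduction to an ODE}
We look for solutions of the form $e^{i\kappa z'}h$, where
\begin{equation}\label{ansatz}
h=e^{\mu v}\big(a\,dv^2+2b\,dv\,dr+c\,dr^2+Kr^2|d\mathbf n|^2\big)
\end{equation}
and $a,b,c,K$ are functions of $r$. They are governed by the equation
\begin{equation}\label{master}
(f\Phi')'+2\mu\Phi'=V_\kappa\Phi,
\end{equation}
where, with $p=\kappa^2r^3$,
$$
V_\kappa=\kappa^2+\frac{1+(8-12r)p+(6r-11)p^2}{r^3(1+p)^2}.
$$
This potential is known \cite{BCP}, see also \cite{HM,Col}. We include a derivation because we need complex parameters and regularity across the horizon.

\begin{lem}\label{recon}
Let $\Re\mu>0$ and $\Re\kappa^2>0$, and let $\Phi\neq0$ be a solution of \eqref{master} which is analytic on $(0,\infty)$. Then there is $h\ne0$ of the form \eqref{ansatz} with $\cP^{(2)}_\infty(e^{i\kappa z'}h)=0$. Each of $a,b,c,K$ is obtained from $\Phi$ by a differential operator whose coefficients are rational and have no pole in $(0,\infty)$.
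\end{lem}

\begin{proof}
We regard $h$ as a tensor on the Schwarzschild factor of \eqref{string}, and denote by $\dot G$ its linearized Einstein tensor. By \eqref{lin}, it suffices that $h$ be trace-free and divergence-free, and that $\mathsf E=\dot G+\frac{\kappa^2}2h$ vanish. We first work in $r>1$ and omit the factor $e^{\mu v}$.

Put $D=\mu+f\partial_r$ and $w=-r^2(a+fb)/\mu$. The conditions on the trace and the divergence are
\begin{equation}\label{TT}
fc=-2(b+K),\quad w'=r^2b,\quad \Big(\mu+\frac1{2r^2}\Big)c=b'+2K'+\frac{2b+6K}r .
\end{equation}
In particular $a=-Dw/r^2$. For trace-free $h$, the formulas for the Einstein tensor of a spherically symmetric metric give
$$
r^2\dot G^r{}_v=\mu W,\qquad r^2\dot G^v{}_v=-W',\qquad r\dot G_{rr}=-rK''-4K'-\mu c .
$$
Here $W=K/2+ra-3rfK-r^2DK$ is the variation of $r(1-|\nabla r|^2)$, with $r$ understood as the area radius. Therefore the components $\mathsf E^\alpha{}_v$ vanish if and only if
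\begin{equation}\label{Ev}
\frac{\kappa^2}2w+\frac{Dw}r+r^2DK+\Big(3r-\frac72\Big)K=0,
\end{equation}
and $\mathsf E_{rr}$ vanishes if and only if
\begin{equation}\label{Er}
rK''+4K'=\Big(\frac{\kappa^2r}2-\mu\Big)c .
\end{equation}

Equations \eqref{TT} and \eqref{Ev} form a regular first order system for $(w,K,b)$ on $r>1$, so they have three independent solutions. For each solution, $\mathsf E$ is trace-free and divergence-free, and has the form \eqref{ansatz} with coefficients $(0,0,e,-fe/2)$. The last equation of \eqref{TT}, applied to $\mathsf E$, is a homogeneous first order equation for $e$. Thus $\mathsf E=0$ as soon as $e(2)=0$. The space $\mathcal S$ of solutions of the full system on $r>1$ consequently has dimension at least two.

For an element of $\mathcal S$, set
$$
S=\kappa^2r+\frac1{r^2},\qquad \beta=\frac1r-\frac3{2r^2},\qquad \Psi=\frac wr+r^2K,\qquad \Xi=\frac{Sw}{2r}.
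$$
Equation \eqref{Ev} becomes
\begin{equation}\label{one}
D\Psi+\beta\Psi=-\Xi .
\end{equation}
From \eqref{TT} and \eqref{Er} we get
$$
(r-1)(b'+rK'')=-rS(b+K)-6(r-1)K'-f(2b+6K).
$$
Inserting this in the derivative of \eqref{Ev} yields
$$
\mu\Psi'=\Big(r-\frac32\Big)K'+\Big(\frac{\kappa^2r^2}2+f\Big)b+\Big(\kappa^2r^2+3-\frac5r\Big)K .
$$
Since $K=\Psi/r^2-w/r^3$ and $b=w'/r^2$, this reads
\begin{equation}\label{two}
(\mu-\beta)\Psi'=\Xi'-\frac{2S'}S\,\Xi+\Big(\kappa^2+\frac1{r^2}-\frac2{r^3}\Big)\Psi .
\end{equation}
We eliminate $\Xi$ between \eqref{one} and \eqref{two}. Then $\Psi/S$ solves \eqref{master} with the potential
$$
\kappa^2+\frac2{r^2}-\frac5{r^3}+2f\frac{S'^2}{S^2}+2\beta\frac{S'}S-\frac{(fS')'}S,
$$
which is equal to $V_\kappa$.

The function $\Psi$ determines $w$ by \eqref{one}, then $K$, $b$, $a$, and finally $c$ by the last equation of \eqref{TT}. So the map $h\mapsto\Psi/S$ is injective from $\mathcal S$ to the two-dimensional space of solutions of \eqref{master} on $r>1$, and hence it is bijective. Its inverse only involves divisions by $r$, $S$ and $\mu+1/(2r^2)$, none of which vanishes for $r>0$. Applied to the given $\Phi$, it produces a tensor which is analytic for $r>0$. By analyticity, the equations also hold for $r\le1$.
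\end{proof}

\subsection{Proof of Proposition~\ref{exist}}
For $r>1$, the function $\zeta=e^{\mu r_*}\Phi$ turns \eqref{master} into
\begin{equation}\label{schr}
L_\kappa\zeta=-\mu^2\zeta,\qquad L_\kappa=-\partial_{r_*}^2+fV_\kappa .
\end{equation}

\emph{The threshold.} For real $\kappa>0$, $L_\kappa$ is self-adjoint on $L^2(\R)$, its essential spectrum is $[0,\infty)$, and its potential depends continuously on $\kappa$ in $L^\infty$. Since $V_\kappa\ge\kappa^2-C$ on $r\geq1$, it is nonnegative for large $\kappa$. On the other hand, $\zeta_0=r/(1+p)$ satisfies
$$
-(f\zeta_0')'+V_\kappa\zeta_0=\frac{p(p-2)}{r^2(1+p)^2}.
$$
Hence
$$
\int_\R\big(|\partial_{r_*}\zeta_0|^2+fV_\kappa\zeta_0^2\big)dr_*=\frac13\int_{\kappa^2}^\infty\frac{p-2}{(1+p)^3}\,dp=\frac{2\kappa^2-1}{6(1+\kappa^2)^2}.
$$
As $r_*\to-\infty$, $\zeta_0$ tends to a constant and $fV_\kappa$ decays exponentially. We can therefore cut $\zeta_0$ off slowly, with an arbitrarily small change in the integral. So $L_\kappa$ has a negative eigenvalue when $\kappa^2<1/2$.

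The set of $\kappa>0$ for which $L_\kappa$ has negative spectrum is thus open, nonempty and bounded. Let $\kappa_c$ be its supremum. Then $L_{\kappa_c}\ge0$, and by continuity there are $\kappa_n\to\kappa_c$ and $0<\mu_n\to0$ such that $-\mu_n^2$ is an eigenvalue of $L_{\kappa_n}$.

\emph{The Evans function.} Let $(\mu,\kappa)$ vary in a small complex neighborhood of $(0,\kappa_c)$. Equation \eqref{master} has a regular singular point at $r=1$, with exponents $0$ and $-2\mu$, and no other singular point in $(0,\infty)$. Let $\Phi_-$ be its analytic solution with $\Phi_-(1)=1$, and $\zeta_-=e^{\mu r_*}\Phi_-$. Both are holomorphic in $(\mu,\kappa)$.

On a fixed half-line $r_*\ge l$, the real part of $fV_\kappa+\mu^2$ has a positive lower bound. By the Lax--Milgram lemma, \eqref{schr} has a unique solution $\zeta_+$ which belongs to $H^1(l,\infty)$ and equals $1$ at $l$. It is holomorphic in $(\mu^2,\kappa)$ and decays exponentially with all its derivatives.

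Let $\mathcal D(\mu,\kappa)=\zeta_+\partial_{r_*}\zeta_--\zeta_-\partial_{r_*}\zeta_+$. This function is holomorphic, and real for real arguments. It vanishes at $(\mu_n,\kappa_n)$, hence at $(0,\kappa_c)$. At the latter point we thus have $\zeta_+=c_*\Phi_-$ with $c_*\ne0$, together with $\partial_\mu\zeta_+=0$ and $\partial_\mu\zeta_-=r_*\Phi_-+\partial_\mu\Phi_-$. Evaluating the Wronskian as $r_*\to-\infty$, we obtain the nondegeneracy condition
$$
\partial_\mu\mathcal D(0,\kappa_c)=c_*\neq0 .
$$
The zeros of $\mathcal D$ near $(0,\kappa_c)$ therefore form the graph of a holomorphic function $\mu(\kappa)$. It is real for real $\kappa$, and $\mu(\kappa_n)=\mu_n$.

\emph{The boost.} We have $\mu t'+i\kappa z'=\sigma t+ikz$ with
$$
\sigma=\sqrt2\mu-i\kappa,\qquad k=\sqrt2\kappa+i\mu .
$$
Take $\kappa=\kappa_n+iq$, with $q$ real, and $\mu=\mu(\kappa)$. Then $\Im k=\sqrt2q+\Re\mu(\kappa_n+iq)$. At $q=0$ this equals $\mu_n>0$. Its derivative in $q$ is $\sqrt2-\Im\mu'(\kappa)$, which is at least $1$ near $\kappa_c$ because $\mu'(\kappa_c)$ is real. For large $n$ there is thus $q\in[-\mu_n,0)$ such that $k$ is real. For this $q$,
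$$
\Re\mu=-\sqrt2\,q>0,\qquad \Re\sigma=-q>0 .
$$
We apply Lemma~\ref{recon} to $\Phi_-$. Since $e^{\mu r_*}\Phi_-$ is a multiple of $\zeta_+$, the resulting solution is $e^{\sigma t}u$ with $0\neq u\in H^\infty_k$. \qed

\subsection{Proof of Proposition~\ref{gauge}}
We first note that a smooth profile $U$ in the kernel of \eqref{normal} which vanishes for $r\ge1$ vanishes identically. Indeed, for $r<1$ the quantity
$$
e(r)=\int_{S^2}|a_0||\partial_rU|^2+|\nabla_{S^2}U|^2+|U|^2
$$
satisfies $|e'|\le Ce/(1-r)$, and it vanishes to infinite order at $r=1$.

Consider next a complex solution of the scalar wave equation, or of the Maxwell equations, of the form $e^{\sigma t}u$ with $u\in H^\infty_k$ and $\Re\sigma>0$. We contract its Hermitian energy-momentum tensor with $T$. This gives a conserved current which does not depend on $z$. Let $J(t)\ge0$ be its flux through the part $\{r\ge1,\ 0\le z\le1\}$ of the slice at time $t$. The lateral fluxes cancel, and the flux through $r=1$ is nonnegative, so $J$ is nonincreasing. But $J(t)=e^{2t\Re\sigma}J(0)$, and hence $J=0$. As $T$ is timelike for $r>1$, the Maxwell field, or the gradient of the scalar field, vanishes there. In the scalar case the field itself vanishes, because $\sigma\ne0$.

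(a) Let $\xi=e^{\sigma t}u$ solve $\Box\xi=0$. Since $g_\infty$ is Ricci-flat, $\dv\xi$ solves the scalar wave equation, so it vanishes for $r\ge1$. Then $d\xi$ is a Maxwell field in $r\geq1$, so it vanishes too. By Cartan's formula, $\sigma\xi=d(\xi(\partial_t))$, and $\Box(\xi(\partial_t))=\sigma\dv\xi=0$. Thus $\xi=0$ for $r\ge1$, and therefore everywhere.

(b) Since $Z$ is parallel, it annihilates the curvature, and $\Box(h(Z,\cdot))=0$. By (a), $h(Z,\cdot)=0$. In the original coordinates of \eqref{near}, the profile of $h$ solves an elliptic system with analytic coefficients on $r>1$. If $h$ vanished on $\cU$, it would vanish for $r\ge1$, and hence identically. \qed

\subsection{Infinitesimal diffeomorphisms}\label{s34}
We record three elementary facts about vector fields $\xi$ on $\cU$. First,
\begin{equation}\label{ZZ}
h=\cL_\xi g_\infty\ \text{ and }\ h(Z,\cdot)=0\quad\Longrightarrow\quad \cL_Z^2h=0 .
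\end{equation}
Indeed, in the product coordinates of \eqref{string} we have $\partial_{z'}\xi_{z'}=0$ and $\partial_{z'}\xi_\alpha=-\partial_\alpha\xi_{z'}$, so $\partial_{z'}^2\xi=0$. The argument is valid in the sense of distributions, so $\xi\in C^1$ is enough.

Second, the Killing fields of $g_\infty$ on $\cU$ are the fields $\alpha\partial_t+\beta\partial_z+\Omega$, where $\alpha,\beta$ are constants and $\Omega$ is an infinitesimal rotation of $Y$. Indeed, $\pm Z$ are the only unit vectors which annihilate the curvature. So a Killing field commutes with $Z$, and it is the sum of a constant multiple of $Z$ and a Killing field of the Schwarzschild metric.

Third, $\nabla^2\xi$ is a linear combination of components of $\nabla\cL_\xi g$ and of $\mathrm{Riem}\otimes\xi$. Hence, uniformly for $R\in[R_0,\infty]$,
\begin{equation}\label{korn}
\|\xi\|_{C^2(\cU)}\le C\big(\|\cL_\xi g_R\|_{C^1(\cU)}+\|\xi\|_{C^1(\cU)}\big).
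\end{equation}
Let $\Pi$ be the $L^2(\cU)$ projection on the Killing fields of $g_\infty$. By compactness, \eqref{korn} implies
\begin{equation}\label{korn2}
\|\xi-\Pi\xi\|_{C^2(\cU)}\le C\|\cL_\xi g_\infty\|_{C^1(\cU)} .
\end{equation}

\section{Resolvent bounds at bounded frequencies}\label{s4}

In this section $\cP_R$ is either of the two wave operators. The main estimate is the following one, in which neither $C$ nor $\rho$ depends on $R$.

\begin{lem}\label{apriori}
There exists $s_0\ge2$ with the following property. For every $s\ge s_0$, every compact set $\mathcal K\subset\{\Re\sigma>0\}$ and every $k_1>0$, there are $C$ and $\rho$ such that
\begin{equation}\label{key}
\|u\|_s\le C\big(\|P_R(\sigma)u\|_{s-1}+\|u\|_{s-1,\{\varpi\le\rho\}}\big)
\end{equation}
for all $R\in[R_0,\infty]$, $\sigma\in\mathcal K$, $|k|\le k_1$ and $u\in H^\infty_k$.
\end{lem}

It has the following two consequences.

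\begin{lem}\label{fred}
Fix $R\in[R_0,\infty]$ and $k$. The eigenvalues of $(\cP_R,k)$ have no accumulation point in $\{\Re\sigma>0\}$. At the other points of this half-plane, $P_R(\sigma)$ is a bijection of $H_k^\infty$, and its inverse is a holomorphic family of bounded operators $H^{s-1}_k\to H^s_k$ for each $s\ge s_0$. If $\Re\sigma>0$, every solution $u\in H_k^{s_0+1}$ of $P_R(\sigma)u=0$ belongs to $H^\infty_k$.
\end{lem}

\begin{proposition}[Convergence of the spectrum]\label{conv}
Let $R_n\to\infty$, the value $R_n=\infty$ being allowed. Let $k_n\to k$ be frequencies on $\Sigma_{R_n}$, and let $s\ge s_0+1$.
\begin{enumerate}
\item[(a)] Suppose that $\sigma_n\to\sigma$ with $\Re\sigma>0$, and that $u_n\in H^\infty_{k_n}$ satisfies $\|u_n\|_s=1$ and $\|P_{R_n}(\sigma_n)u_n\|_{s-1}\to0$. Then a subsequence of the profiles converges in $H^{s-1}_{loc}$ to the profile of some $u\in H^\infty_k$, with $u\ne0$ and $P_\infty(\sigma)u=0$.
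\item[(b)] Let $\mathcal K\subset\{\Re\sigma>0\}$ be a compact set containing no eigenvalue of $(\cP_\infty,k)$. For large $n$ it contains no eigenvalue of $(\cP_{R_n},k_n)$, and $P_{R_n}(\sigma)^{-1}:H^{s-1}_{k_n}\to H^s_{k_n}$ is bounded uniformly in $n$ and $\sigma\in\mathcal K$.
\item[(c)] Every eigenvalue of $(\cP_\infty,k)$ is the limit of a sequence of eigenvalues $\sigma_n$ of $(\cP_{R_n},k_n)$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Lemma~\ref{apriori}}
We treat three regions separately.

\emph{Near and inside the horizon.} Let $U$ be a smooth profile supported in $3/4\le r<1+\delta$, where $\delta<1$ will be chosen below. Put $\mathcal N=\|P_R(\sigma)U\|_{H^{s-1}}+\|U\|_{H^{s-1}}$. By \eqref{normal}, the function $V=\partial_r^{s-1}U$ solves
$$
a_\nu V''+\Delta_{\gamma_\nu}V+\big((s-1)a_\nu'+b_0+b_1\big)V'+\Theta V=H,\qquad \|H\|_{L^2}\le C\mathcal N .
$$
We multiply by $e^{\Lambda r}\overline{V'}$, integrate with respect to $dr\,d\mathrm{vol}_{\gamma_\nu}$ and take the real part. Let $\nabla$ be the gradient of $\gamma_\nu$. The boundary term at $r=3/4$ is the integral of $\frac12e^{\Lambda r}(-a_\nu|V'|^2+|\nabla V|^2)$, which is nonnegative because $a_\nu(3/4)<0$. Since $\Re b_1\ge0$, we obtain
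\begin{multline*}
\int e^{\Lambda r}\Big[\Big(\big(s-\tfrac32\big)a_\nu'-|b_0|-\tfrac\Lambda2a_\nu\Big)|V'|^2+\tfrac\Lambda2|\nabla V|^2\Big]\\
\le\int e^{\Lambda r}\big(C_1|\nabla V|+C_1|V|+|H|\big)|V'|,
\end{multline*}
where $C_1$ depends only on $\mathcal K$ and $k_1$. By \eqref{signs}, we can fix $s_0$, independently of $R$, $\sigma$ and $k$, so that $(s_0-\frac32)a_\nu'-|b_0|\ge3$ for $r\le2$. We take $\Lambda=C_1^2+2$, and then $\delta$ such that $\Lambda a_\nu\le2$ for $r\le1+\delta$. Young's inequality gives
$$
\|\partial_r^sU\|_{L^2}+\|\nabla\partial_r^{s-1}U\|_{L^2}\le C\mathcal N .
$$
For $2\le j\le s$, we apply $\partial_r^{s-j}$ to the equation and use the ellipticity of $\Delta_{\gamma_\nu}$ on each sphere. This gives
$$
\|\partial_r^{s-j}U\|_{L^2_rH^j(S^2)}\le C\big(\|\partial_r^{s-j+2}U\|_{L^2_rH^{j-2}(S^2)}+\mathcal N\big).
$$
By induction on $j$, $\|U\|_{H^s}\le C\mathcal N$.

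\emph{Far from the ring.} Since $\varpi\le d+d^2$, the distance $d$ is large on $\{\varpi\ge\rho_1\}$ when $\rho_1$ is large, uniformly in $R$. By Lemma~\ref{geom}(b), the operator $\varpi^3P_R(\sigma)\varpi^{-3}$ differs there from $\frac{1-\nu}{1-\lambda}\Delta_X-\sigma^2$ by a second order operator whose coefficients are $O(1/d)$, together with their derivatives. For $\sigma\in\mathcal K$, $\sigma^2$ stays away from $(-\infty,0]$, and so
$$
\Big|\frac{1-\nu}{1-\lambda}|\xi|^2+\sigma^2\Big|\ge c(1+|\xi|^2),\qquad \xi\in\R^4 .
$$
We use Plancherel's identity, in $Y$ only if $R=\infty$, and absorb the error by fixing $\rho_1$ large. Then $\|u\|_{s+1}\le C\|P_R(\sigma)u\|_{s-1}$ whenever $u$ is supported in $\{\varpi\ge\rho_1\}$.

\emph{The intermediate region.} For $1+\delta/4\le r\le5$, the operator \eqref{normal} is uniformly elliptic on profiles. This is where fixing the frequency $k$ removes the difficulty caused by the ergoregion. For $r\ge4$, $\partial_t$ is uniformly timelike, so $P_R(\sigma)$ is uniformly elliptic in $X$. Interior elliptic estimates, summed over unit balls in the second case, show that the $H^s$ norm of $u$ on $\{r\ge1+\delta/2,\ \varpi\le2\rho_1\}$ is bounded by the right-hand side of \eqref{key}, for a suitable $\rho$.

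Finally, we apply the first two estimates to $\chi_1(r)u$ and $\chi_2(\varpi)u$. The cutoffs are chosen with derivatives supported in $1+\delta/2\le r\le1+\delta$ and in $\rho_1\le\varpi\le2\rho_1$. The commutators have order one and are supported in the intermediate region, so \eqref{key} follows. \qed

\subsection{Proof of Lemma~\ref{fred}}
For $s\ge s_0$, let $\mathcal X^s$ be the completion of $H^\infty_k$ for the norm $\|u\|_s+\|P_R(1)u\|_{s-1}$. We have $H^{s+1}_k\subset\mathcal X^s\subset H^s_k$. Since $P_R(\sigma)-P_R(1)$ has order one, $P_R(\sigma):\mathcal X^s\to H^{s-1}_k$ is a holomorphic family of bounded operators. By \eqref{key} and Rellich's theorem, these operators have closed range and finite-dimensional kernel for $\Re\sigma>0$. The index of a continuous family of semi-Fredholm operators is locally constant \cite[Chapter IV, \S5]{Kato}, so it is constant in this half-plane.

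Let $\sigma>\max(\Gamma_1,\Gamma_{s+1})$ be real. Then $P_R(\sigma)$ is injective by \eqref{energy}. Given $H\in H^\infty_k$, let $u(t)$ solve $\cP_Ru=0$ with $u(0)=0$ and $g_R^{tt}\partial_tu(0)=H$. By \eqref{energy}, $\hat u=\int_0^\infty e^{-\sigma t}u(t)\,dt$ belongs to $H^{s+1}_k$, and $P_R(\sigma)\hat u=H$. The range is dense and closed, so $P_R(\sigma)$ is invertible. Hence the family is Fredholm of index zero. By the analytic Fredholm theorem, it has a holomorphic inverse outside a discrete set.

It remains to see that the kernel does not depend on $s$. When $s$ increases, the kernel can only become smaller. The annihilator of the range can only become larger, because $H_k^s$ is dense in $H_k^{s-1}$. Since both have the same dimension, the kernel is constant, and so it is contained in $H^\infty_k$. \qed

\subsection{Proof of Proposition~\ref{conv}}
(a) Along a subsequence, the profiles converge weakly in $H^s$ and strongly in $H^{s-1}$ on each bounded part of $\{r\ge3/4\}$. The limit defines an element $u\in H^s_k$, and $P_\infty(\sigma)u=0$ by Lemma~\ref{geom}(a). By \eqref{key}, $\|u_n\|_{s-1,\{\varpi\le\rho\}}$ is bounded below. Since $r\le2\varpi$, this gives $u\ne0$. By Lemma~\ref{fred}, $u\in H^\infty_k$.

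(b) If the bound $\|u\|_s\le C\|P_{R_n}(\sigma)u\|_{s-1}$ did not hold uniformly for $n$ large, $\sigma\in\mathcal K$ and $u\in H^\infty_{k_n}$, then (a) would give an eigenvalue of $(\cP_\infty,k)$ in $\mathcal K$. We conclude by Lemma~\ref{fred}.

(c) Let $P_\infty(\sigma)u=0$ with $0\ne u\in H^\infty_k$, and let $U$ be the profile of $u$. Take a closed disc centered at $\sigma$, contained in the right half-plane, in which $\sigma$ is the only eigenvalue of $(\cP_\infty,k)$. Suppose that, along a subsequence, it contains no eigenvalue of $(\cP_{R_n},k_n)$. The resolvents are then holomorphic in the disc, and by (b) they are uniformly bounded on its boundary. By the maximum principle they are uniformly bounded at $\sigma$. Thus
$$
\|u_{n,\rho}\|_s\le C\|P_{R_n}(\sigma)u_{n,\rho}\|_{s-1},\qquad u_{n,\rho}=e^{ik_nz}\chi(r/\rho)U .
$$
Letting $n\to\infty$ and then $\rho\to\infty$, we find $\|u\|_s\le C\|P_\infty(\sigma)u\|_{s-1}=0$, a contradiction. As the disc can be taken arbitrarily small, (c) follows. \qed

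\section{Proof of Theorem~\ref{th1} (linear instability)}\label{s5}

\subsection{Choice of an almost most unstable eigenvalue}\label{s51}
Let $\gamma_*$ be the supremum of the real parts of the eigenvalues of $(\cP_\infty^{(2)},k)$, over all $k\in\R$. By Proposition~\ref{exist} and \eqref{energy}, $0<\gamma_*\le\Gamma_1$. We fix $k_*$ and an eigenvalue $\sigma_*$ of $(\cP^{(2)}_\infty,k_*)$ such that
\begin{equation}\label{most}
2\Re\sigma_*>\gamma_* .
\end{equation}
By Proposition~\ref{conv}(c) with $R_n=\infty$, we may assume that $k_*\ne0$. By complex conjugation, we may assume that $k_*>0$. We set $\gamma_0=\frac12\Re\sigma_*$.

\subsection{Construction of the modes of the ring}

\begin{proposition}\label{modes}
Let $R_n\to\infty$ be finite, and let $m_n$ be integers with $k_n=m_n/R_n\to k_*$. Along a subsequence, $g_{R_n}$ has unstable modes $h_n=e^{\sigma_nt}u_n$, with $u_n\in H^\infty_{k_n}$, such that $\sigma_n\to\sigma_*$ and $\sup_n\|u_n\|_s<\infty$ for every $s$. Moreover, $h_n$ converges in $C^\infty(\cU)$ to a solution $h_\infty=e^{\sigma_*t}u_\infty$ of $\cP_\infty^{(2)}h_\infty=0$, with $0\ne u_\infty\in H^\infty_{k_*}$.
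\end{proposition}

\begin{proof}
Proposition~\ref{conv}(c) gives $\sigma_n\to\sigma_*$ and $u_n\in H^\infty_{k_n}$ with $\cP^{(2)}_{R_n}h_n=0$. We normalize $\|u_n\|_{s_0+1}=1$. The bounds for all $s$ follow from \eqref{key} by induction, and the convergence then follows from Proposition~\ref{conv}(a).

By \eqref{lin}, $\cP_{R_n}^{(1)}\mathcal Bh_n=0$. By Propositions~\ref{gauge}(a) and~\ref{conv}(b), $\sigma_n$ is not an eigenvalue of $(\cP^{(1)}_{R_n},k_n)$ for large $n$. So $\mathcal Bh_n=0$ and $D\Ric(h_n)=0$.

Suppose that $h_n=\cL_{\xi_n}g_{R_n}$ on $\{r>1\}$ for infinitely many $n$. Taking a Fourier component in $\psi$, we may assume that $\xi_n$ has frequency $k_n$. If $\|\xi_n\|_{C^1(\cU)}$ is unbounded, then by \eqref{korn} a subsequence of $\xi_n/\|\xi_n\|_{C^1(\cU)}$ converges in $C^1$ to a nonzero complex Killing field of $g_\infty$ of frequency $k_*\neq0$. This is impossible, because all the Killing fields commute with $\partial_z$. So $\xi_n$ is bounded, and in the limit $h_\infty=\cL_\xi g_\infty$ on $\cU$. By Proposition~\ref{gauge}(b) and \eqref{ZZ},
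$$
0=\cL_Z^2h_\infty=(\sigma_*+i\sqrt2k_*)^2h_\infty\quad\text{on }\cU .
$$
Since $\Re\sigma_*>0$, this contradicts Proposition~\ref{gauge}(b).
\end{proof}

If Theorem~\ref{th1} failed with $R_1=n$ and $I=[k_*,k_*+1/n]$ for every large $n$, we would obtain a sequence $(R_n,m_n)$ contradicting Proposition~\ref{modes}. This proves Theorem~\ref{th1}. \qed

\section{Proof of Theorem~\ref{th2} (nonlinear instability)}\label{s6}

It suffices to show that every sequence of finite $R_n\to\infty$ has a subsequence along which the conclusion holds with some $\eta>0$ independent of $n$. We take $m_n=\lfloor R_nk_*\rfloor$ and the subsequence given by Proposition~\ref{modes}. We mostly drop the index $n$, and write $\gamma=\Re\sigma\ge\gamma_0$. Unless stated otherwise, constants do not depend on $n$.

\subsection{The reduced equations}
We use the wave map gauge relative to $g_R$. Set
$$
\Upsilon(g)_\alpha=g_{\alpha\beta}g^{\gamma\delta}\big(\Gamma(g)-\Gamma(g_R)\big)^\beta_{\gamma\delta},\qquad
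\cE(g)=-2\big(\Ric(g)-\delta_g^*\Upsilon(g)\big),
$$
where $\Gamma(g)$ denotes the Christoffel symbols. For $g=g_R+h$ we have, in Cartesian coordinates,
\begin{equation}\label{reduced}
\cE(g)=\cP_R^{(2)}h+(g^{\alpha\beta}-g_R^{\alpha\beta})\partial_\alpha\partial_\beta h+Q(X,h,\partial h).
\end{equation}
The function $Q$ is smooth and vanishes to second order at $(h,\partial h)=0$. By Lemma~\ref{geom}(c), its derivatives are bounded near this point, uniformly in $X$ and $R$. The map $\cE$ commutes with translations in $t$ and rotations in $\psi$. The Bianchi identity gives
\begin{equation}\label{bianchi}
\Box_g\Upsilon(g)+\Ric(g)\cdot\Upsilon(g)=\mathcal B_g\cE(g).
\end{equation}

All the fields below are invariant under the rotation $\psi\mapsto\psi+2\pi/m$. For such fields,
\begin{equation}\label{sob}
\|w\|_{L^\infty}\le C\|w\|_3,
\end{equation}
in spite of the factor $R^{-1/2}$ in the norm. Indeed, $m$ is comparable to $R$. If a unit ball is centered in $\{r_2\ge R/2\}$, its $m$ images have bounded overlap, so the $H^3$ norm of $w$ on it is at most $C\|w\|_3$. On $\{r_2\le R/2\}$ we have $\varpi\ge R/4$, and the weight gives the same bound. The Moser product and commutator estimates also hold for our norms, as one sees by summing them over unit balls.

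\subsection{Construction of a high order approximate solution}
For $p,q\in\mathbb N$, put $\sigma_{pq}=p\sigma+q\bar\sigma$ and $k_{pq}=(p-q)k$.

\begin{lem}\label{nonres}
For $n$ large, $\sigma_{pq}$ is not an eigenvalue of $(\cP_R^{(1)},k_{pq})$ for any $p+q\ge1$, nor of $(\cP_R^{(2)},k_{pq})$ for any $p+q\ge2$. For fixed $p,q$ and $s>s_0$, the corresponding inverses $H^{s-1}_{k_{pq}}\to H^s_{k_{pq}}$ are bounded uniformly in $n$.
\end{lem}

\begin{proof}
As $n\to\infty$, $\sigma_{pq}$ tends to $p\sigma_*+q\bar\sigma_*$. This is not an eigenvalue for $\cP^{(1)}_\infty$, by Proposition~\ref{gauge}(a). If $p+q\ge2$, it is not an eigenvalue for $\cP^{(2)}_\infty$, by \eqref{most}. So Proposition~\ref{conv}(b) applies to each fixed pair $(p,q)$. When $(p+q)\gamma_0>\Gamma_1$, $\sigma_{pq}$ is not an eigenvalue for any $n$. Hence only finitely many pairs impose a lower bound on $n$.
\end{proof}

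We look for a formal solution of $\cE(g)=0$ of the form
\begin{equation}\label{series}
g_R+\sum_{p+q\ge1}e^{\sigma_{pq}t}u_{pq},\qquad u_{pq}\in H^\infty_{k_{pq}},\quad u_{10}=\tfrac12u,\quad u_{01}=\tfrac12\bar u .
\end{equation}
Here $e^{\sigma t}$ and $e^{\bar\sigma t}$ are treated as independent indeterminates. Expanding \eqref{reduced}, we get
$$
P_R^{(2)}(\sigma_{pq})u_{pq}=H_{pq},\qquad p+q\ge2 .
$$
The source $H_{pq}$ is a finite sum of products, with uniformly smooth coefficients, of at least two earlier $u_{p'q'}$ or their derivatives, and it has frequency $k_{pq}$. By Lemma~\ref{nonres}, \eqref{sob} and induction, the $u_{pq}$ exist, are unique, and satisfy $\|u_{pq}\|_s\le C_{p,q,s}$. By uniqueness, $u_{qp}=\overline{u_{pq}}$.

The truncated sum $h^N=\sum_{1\le p+q\le N}e^{\sigma_{pq}t}u_{pq}$ is therefore real. By Taylor's formula, there is $t_N$ such that
\begin{equation}\label{res}
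\|\cE(g_R+h^N)(t)\|_s\le C_{N,s}e^{(N+1)\gamma t},\qquad t\le t_N .
\end{equation}

The formal solution also satisfies the gauge condition. Indeed, inserting \eqref{series} in $\Upsilon$ gives a formal series $\sum_{p+q\ge1} e^{\sigma_{pq}t}\Upsilon_{pq}$ with $\Upsilon_{pq}\in H^\infty_{k_{pq}}$. By \eqref{bianchi}, a nonzero coefficient with $p+q$ minimal would lie in the kernel of $P_R^{(1)}(\sigma_{pq})$, which Lemma~\ref{nonres} excludes. Hence
\begin{equation}\label{resg}
E_1\big(\Upsilon(g_R+h^N)(t)\big)\le C_Ne^{(N+1)\gamma t},\qquad t\le t_N .
\end{equation}

\subsection{Construction of the exact solution}

\begin{proposition}\label{exact}
There are $t_*$ and $C_*$, independent of $n$, and a smooth metric $g$ on $(-\infty,t_*]\times\Sigma_R$ such that $\Ric(g)=0$ and
\begin{equation}\label{C2}
\sum_{|\alpha|\le2}\|\partial^\alpha_{t,X}(g-g_R-h^1)(t)\|_{L^\infty}\le C_*e^{2\gamma t},\qquad t\le t_* .
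\end{equation}
Moreover, for all $N,s,j$, and with constants which may depend on $n$,
\begin{equation}\label{all}
\|\partial_t^j(g-g_R-h^N)(t)\|_s\le Ce^{(N+1)\gamma t},\qquad t\le t_* .
\end{equation}
\end{proposition}

\begin{proof}
Fix $s\ge5$ and write $g=g_R+h^N+w$. The equation $\cE(g)=0$ takes the form
$$
g^{\alpha\beta}\partial_\alpha\partial_\beta w=\mathcal F(w)-\cE(g_R+h^N).
$$
Here $\mathcal F(w)$ is a smooth function of $X$, of $(w,\partial w)$ and of the derivatives of $h^N$ of order at most two, and it vanishes when $(w,\partial w)=0$.

Let $c_0>0$ be a small fixed constant. Suppose that $E_s(w)\le c_0$, and that $t$ is so negative that the derivatives of $h^N$ of order at most $s+2$ are bounded by $c_0$. Then \eqref{sob} and the Moser estimates give $\|\mathcal F(w)\|_{s-1}\le CE_s(w)$, with $C$ independent of $N$. By the energy estimate and \eqref{res}, there is a quantity $\tilde E_s$, uniformly equivalent to $E_s(w)$, such that
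\begin{equation}\label{gron}
\frac d{dt}\tilde E_s\le\Lambda_s\tilde E_s+C_{N,s}e^{(N+1)\gamma t}.
\end{equation}
The constant $\Lambda_s$ depends neither on $N$ nor on $n$. We increase it so that it also bounds the growth rate in the $E_1$ estimate for the difference of two solutions which obey these smallness conditions.

We now choose $N$ with $(N+1)\gamma_0\ge\Lambda_s+1$. Let $w^\tau$ be the solution with zero Cauchy data at $t=-\tau$. By uniqueness, it is invariant under $\psi\mapsto\psi+2\pi/m$. As long as the smallness conditions hold, \eqref{gron} gives
\begin{equation}\label{west}
E_s(w^\tau(t))\le C'_{N,s}e^{(N+1)\gamma t}.
\end{equation}
By a continuity argument, $w^\tau$ exists and satisfies \eqref{west} on $[-\tau,t_{N,s}]$, where $t_{N,s}$ is independent of $\tau$ and $n$. The equation also bounds $\|\partial_t^2w^\tau\|_{s-2}$. By local compactness, a subsequence converges as $\tau\to\infty$ to a solution $w$ on $(-\infty,t_{N,s}]$ which satisfies \eqref{west}.

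Let $g$ be the metric obtained for $s=5$ and a fixed admissible $N$, and let $t_*=t_{N,5}$. Then \eqref{C2} follows from \eqref{sob}, \eqref{west} and the equation for $\partial_t^2w$.

Let $g'$ be the metric obtained for larger values of $s$ and $N$. Then $E_1(g-g')=O(e^{(\Lambda_5+1)t})$ as $t\to-\infty$. For $t$ sufficiently negative, the estimate for differences gives
$$
E_1((g-g')(t))\le Ce^{\Lambda_5(t+\tau)}e^{-(\Lambda_5+1)\tau},
$$
which tends to $0$ as $\tau\to\infty$. So $g=g'$ for such $t$. Higher regularity persists up to $t_*$, since $E_5(w)$ remains bounded, and time derivatives are recovered from the equation. This proves that $g$ is smooth and satisfies \eqref{all}.

Finally, by \eqref{bianchi}, $\Upsilon(g)$ solves a homogeneous linear wave equation with bounded coefficients. Hence $E_1(\Upsilon(g)(t))\le Ce^{C(t+\tau)}E_1(\Upsilon(g)(-\tau))$. By \eqref{resg} and \eqref{all}, the last factor decays faster than any exponential as $\tau\to\infty$. So $\Upsilon(g)=0$, and $\cE(g)=0$ becomes $\Ric(g)=0$.
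\end{proof}

\subsection{Loss of stationarity}
Let $h_\infty$ be the limit mode of Proposition~\ref{modes}.

\begin{lem}\label{nonstat}
There exists $\theta>0$ such that, for $0<\eps\le\theta$, no metric $\tilde g$ with
$$
\|\tilde g-g_\infty-\eps\Re h_\infty\|_{C^2(\cU)}\le\theta\eps
$$
is locally stationary.
\end{lem}

\begin{proof}
Otherwise there are $\eps_j\to0$ and locally stationary metrics $\tilde g_j=g_\infty+\eps_j(\Re h_\infty+o(1))$, where $o(1)$ refers to $C^2(\cU)$. The associated abelian algebras have dimension at most $15$, so we may assume that they all have the same dimension $l$. Let $\xi_j^1,\dots,\xi_j^l$ be bases of them which are orthonormal in $L^2(\cU)$.

Let $\xi_j$ be one of these $l$ sequences. Since $\cL_{\xi_j}g_\infty=-\cL_{\xi_j}(\tilde g_j-g_\infty)$, \eqref{korn2} gives
$$
\xi_j=\Pi\xi_j+\eps_j\zeta_j,\qquad \|\zeta_j\|_{C^2}\le C\|\xi_j\|_{C^2}.
$$
As $\Pi\xi_j$ is bounded, $\xi_j$ and $\zeta_j$ are bounded in $C^2$. Along a subsequence they converge in $C^1$, to a Killing field $\xi=\alpha\partial_t+\beta\partial_z+\Omega$ of $g_\infty$ and to a field $\zeta$. Dividing the equation $\cL_{\xi_j}\tilde g_j=0$ by $\eps_j$, we get in the limit
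$$
\Re\cL_\xi h_\infty=-\cL_\zeta g_\infty .
$$
The left-hand side annihilates $Z$, by Proposition~\ref{gauge}(b) and because $[\xi,Z]=0$. So \eqref{ZZ} shows that the real part of $(\sigma_*+i\sqrt2k_*)^2\cL_\xi h_\infty$ vanishes on $\cU$. Differentiating in $z$ and using $k_*\ne0$, we see that the imaginary part vanishes too. Hence
$$
(\alpha\sigma_*+i\beta k_*)h_\infty+\cL_\Omega h_\infty=0\quad\text{on }\cU .
$$
The set $\cU$ is invariant under rotations of $Y$, so $\cL_\Omega$ is skew-symmetric on $L^2(\cU)$. Taking the real part of the scalar product with $h_\infty$, we find $\alpha\Re\sigma_*\|h_\infty\|^2_{L^2(\cU)}=0$. Thus $\alpha=0$.

The limits $\xi^1,\dots,\xi^l$ are therefore independent commuting elements of $\R\partial_z\oplus\mathfrak{so}(3)$. They lie in the span of $\partial_z$ and of a single rotation $\Omega_0\neq0$. Choose a point of $\cU$ where $\Omega_0$ does not vanish. At this point the $\xi^a$ are independent and tangent to the spacelike slice, so the matrix $g_\infty(\xi^a,\xi^b)$ is positive definite. The same is then true of $\tilde g_j(\xi_j^a,\xi_j^b)$ for large $j$. So no field of the algebra is timelike at this point, which is a contradiction.
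\end{proof}

\subsection{End of the proof of Theorem~\ref{th2}}
Let $g$ be given by Proposition~\ref{exact}, and let $\eps>0$ be small and independent of $n$. Define $t_\eps$ by $e^{\gamma t_\eps}=\eps$. Since $\gamma\le\Gamma_1$, we have $t_\eps\le t_*$ if $\eps$ is small enough. We translate time so that $t_\eps$ becomes $0$. This multiplies $h_n$ by $\eps e^{it_\eps\Im\sigma}$, and we remove the phase by a rotation in $\psi$, which is possible because $m\neq0$.

The resulting vacuum metric, still denoted by $g$, is defined for $t\le0$. By \eqref{all} with $N=1$, it satisfies (i) with $h=\eps h_n$. By \eqref{C2},
$$
\|g-g_{R_n}-\eps\Re h_n\|_{C^2(\cU)}\le C\eps^2,
$$
with $C$ independent of $n$ and $\eps$. We fix $\eps\le\theta$ such that $C\eps\le\theta/4$. Since $g_{R_n}\to g_\infty$ and $h_n\to h_\infty$ in $C^2(\cU)$, we have for large $n$
$$
\|g-g_\infty-\eps\Re h_\infty\|_{C^2(\cU)}\le\theta\eps/2 .
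$$
Lemma~\ref{nonstat} now gives (ii) with $\eta=\theta\eps/2$.

Finally, (i) implies $E_s((g-g_R)(t))\le Ce^{\gamma t}$, which gives $T^\delta$. Since $g$ is $C^0$-close to $g_R$, $t$ is a time function and the speed of light is bounded. Moreover, past-directed causal curves cannot leave through $r=3/4$. So $[-T^\delta,0]\times\Sigma_R$ lies in the future domain of dependence of the slice $\{t=-T^\delta\}$. This proves Theorem~\ref{th2}. \qed

\subsection{Final remark}
The threshold $R_1$ is obtained by compactness and is not explicit. The computations of \cite{SW,FMR} indicate that the remaining Emparan--Reall rings are unstable as well, and those of \cite{FKT} suggest that the horizon of a perturbed thin ring pinches off in finite time. Our argument does not address either question.

\end{document}
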